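# Sharp bounds on fillings in hyperbolic Hadamard spaces

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

We determine how fast the higher filling functions of a Gromov hyperbolic space of nonpositive curvature can grow. The lower bound comes from Stokes' formula, applied in a convex set which is controlled by the Hahn–Banach theorem. The upper bound comes from averaging.

A *Hadamard space* is a complete CAT(0) space. Our chains are the integral currents of [AK], and ${\rm M}$ is their mass. For a $k$-cycle $T$ and for $v>0$, set
$${\rm Fill}(T)=\inf\{{\rm M}(S)\mid \partial S=T\},\qquad {\rm FV}_{k+1}(v)=\sup\{{\rm Fill}(T)\mid {\rm M}(T)\le v\}.$$
A *cone inequality* is a bound ${\rm Fill}(T)\le C\,{\rm diam}({\rm spt}\,T)\,{\rm M}(T)$. Hadamard spaces satisfy one in each dimension. The hyperbolic ones also satisfy ${\rm FV}_2(v)\le Cv$. Wenger posed the following problem in the introduction of [We3], and noted that it was open even for Hadamard spaces.

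**Question 1.** *Let $X$ be a geodesic Gromov hyperbolic space with cone inequalities in dimensions $1,\dots,k$, where $k\ge2$. Is ${\rm FV}_{k+1}(v)\le Cv$?*

**Question 2.** *What is the optimal bound on ${\rm FV}_{k+1}$ for hyperbolic Hadamard spaces?*

The answer to Question 1 is negative for every $k\ge 2$.

**Theorem 1.** *For every $\varepsilon>0$ there exists a proper Hadamard space $X$ with the following properties.*

*(i) There is a map $\pi$ from $X$ onto a proper CAT($-1$) space such that*
$$d(\pi x,\pi y)\le d(x,y)\le d(\pi x,\pi y)+\varepsilon .$$
*In particular, $X$ is Gromov hyperbolic.*

*(ii) For every $k\ge2$ there exists $c>0$ such that ${\rm FV}_{k+1}(v)\ge c\,v\log\log v$ for all large $v$.*

Complete CAT($-1$) spaces satisfy linear inequalities in all dimensions [We2]. Hence:

**Corollary.** *For $k\geq 2$, the linear filling inequality for $k$-cycles is not a quasi-isometry invariant of proper hyperbolic Hadamard spaces. It is not even preserved by $(1,\varepsilon)$-quasi-isometries.*

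The growth rate in Theorem 1 is the largest possible, which answers Question 2.

**Theorem 2.** *Let $X$ be a $\delta$-hyperbolic Hadamard space, not necessarily proper, and let $k\ge2$. Then every $k$-cycle $T$ in $X$ satisfies*
$${\rm Fill}(T)\le C(k,\delta)\,{\rm M}(T)\,\log\log({\rm M}(T)+20).$$

**Remark (earlier results).** The linear inequality holds for hyperbolic groups, and for hyperbolic spaces with suitably bounded local geometry (Lang [L], see also Mineyev [M]). For general hyperbolic Hadamard spaces, the best previous bound known to us is Wenger's ${\rm FV}_{k+1}(v)\le C_\alpha v^{\alpha}$, for all $\alpha>1$ and $v\ge1$ [We3].

For Hadamard spaces, Question 1 is the rank one case of Gromov's conjecture on linear fillings at and above the asymptotic rank ([Gr1], 6.B$_2$), without the hypothesis of cocompactness. Peteranderl [P] has recently proved the linear inequality in every rank when the asymptotic Nagata dimension is finite. Stadler [Sta] has constructed counterexamples in each rank $\nu\ge2$, with ${\rm FV}_{\nu+1}(v)\ge cv\log v$. Theorem 1 settles the remaining rank, and Theorem 2 shows that the rate $v\log v$ cannot occur there. Our example lies in a Hilbert bundle, and we do not decide whether a finite-dimensional one exists.

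The method comes from Sikorav's paper [Si], which does not consider these questions. To find a primitive with prescribed pointwise bounds, he writes down the inequalities on chains that it would imply, and shows by Hahn–Banach that they are the only obstruction. We use both directions of this principle.

1) We build a flat Hilbert bundle over a CAT($-1$) cone, with fibres that expand only linearly. A bounded closed form on it forces a certain cycle to have large fillings.

2) This bundle is not hyperbolic, so we must enclose the cycle in a convex set with small fibres. That requires functions on hyperbolic space with prescribed bounds on their values, gradients and Hessians. We prove the dual inequality for $0$-chains, and Hahn–Banach supplies the functions.

**Contents**

1. Currents and nonpositive curvature
2. An embedding of hyperbolic space and a bounded form
3. Construction of a barrier by Hahn–Banach
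4. A thin convex set in a twisted cone
5. Answer to Question 1
6. Answer to Question 2

## 1. Currents and nonpositive curvature

We fix $k\ge2$. Unless otherwise stated, $C$ and $c$ denote positive constants depending only on $k$. The following known results will be used.

1) **Parametrizations** ([AK], sections 4 and 9). An integral $k$-current can be written $T=\sum_i(\psi_i)_\#[\theta_i]$. Here $\psi_i$ is a bilipschitz map defined on a compact subset of $\mathbb R^k$, the images are disjoint, and $\theta_i$ is integrable and integer-valued. For Lipschitz functions $f_0,\dots,f_k$ with $f_0$ bounded,
$$T(f_0,\dots,f_k)=\sum_i\int\theta_i\,\psi_i^*(f_0\,df_1\wedge\dots\wedge df_k).$$
The boundary is defined by $\partial S(f_0,\dots,f_k)=S(1,f_0,\dots,f_k)$.

Let ${\rm Jac}$ denote the Jacobian of the metric derivative. Then ${\rm M}(T)$ agrees with $\sum\int|\theta_i|\,{\rm Jac}(\psi_i)$ up to a factor $C$. For a Lipschitz map $\Phi$ one has ${\rm M}(\Phi_\#T)\le C\sum\int|\theta_i|\,{\rm Jac}(\Phi\circ\psi_i)$.

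2) **Cones and homotopies** [We1]. A $k$-cycle $T$ in a Hadamard space satisfies the cone inequality, and also ${\rm Fill}(T)\le C\,{\rm M}(T)^{1+1/k}$. Suppose that ${\rm spt}\,T$ is compact, and that a Lipschitz map $\Phi:{\rm spt}\,T\to X$ is locally $\Lambda$-Lipschitz ($\Lambda\ge1$) and moves points by at most $D$. Then the geodesic homotopy gives
$${\rm Fill}(T-\Phi_\#T)\le CD\Lambda^k\,{\rm M}(T).$$

3) **Thick-thin decomposition.** *In a Hadamard space, every $k$-cycle $T$ of mass $v>1$ is a sum of cycles $T_0+\sum_{i\ge1}T_i$ such that*
$${\rm M}(T_0)+\tfrac12\sum_{i\ge1}{\rm M}(T_i)\le v,\qquad {\rm diam}({\rm spt}\,T_i)\le C\quad(i\ge1),$$
$$\|T_0\|(B(x,t))\ge ct^k\qquad\text{for }x\in{\rm spt}\,T_0,\quad t\le5\,({\rm M}(T_0)/v)^{1/k}.$$
This is the decomposition theorem of [We3], section 4, with the parameters there equal to $\alpha=k$, $\lambda=1/3$, $\delta=v^{-1/k}$.

4) **Barycenters** [Stu]. In a Hadamard space, the barycenter map on finitely supported probability measures is $1$-Lipschitz for the Wasserstein distance $W_1$. It sends the Dirac mass at $x$ to $x$.

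5) **CAT($\kappa$) spaces** ([BH], II.3, II.4, II.11). A closed nonpositively curved manifold without closed geodesics of length $<2\pi$ is CAT(1). The hyperbolic cone over a CAT(1) space is CAT($-1$). A complete, simply connected, locally CAT(0) length space is CAT(0). Gluing at a point preserves the CAT($\kappa$) property.

6) **Warped products.** *Let $U$ and $F$ be Hadamard spaces and let $f:U\to[0,\infty)$ be convex and Lipschitz. Then $U\times_fF$ is a Hadamard space.*

For $f>0$ this is the theorem of Alexander and Bishop [AB]. In general the fibres over $f^{-1}(0)$ are collapsed to points. The result is a complete length space, whose distance is the decreasing limit of the distances for $f+t$ as $t\downarrow0$. The four-point characterization of CAT(0) ([BH], II.1.11) passes to this limit.

## 2. An embedding of hyperbolic space and a bounded form

Let $\mathbb H$ be the oriented real hyperbolic space of dimension $k$, and fix $o\in\mathbb H$. Let $a(x)$ be the coordinate of $x$ in the Klein model, the unit ball of $\mathbb R^k$, with $a(o)=0$. Define
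$$\varphi(x)=\sum_{j\ge1}j^{-1/2}\,a(x)^{\otimes j}\ \in\ \bigoplus_{j\ge1}(\mathbb R^k)^{\otimes j},$$
and let $E$ be the closed span of $\varphi(\mathbb H)$ in this Hilbert sum. The map $\varphi$ is smooth, $\varphi(o)=0$, and
$$\langle\varphi(x),\varphi(y)\rangle=-\log\big(1-a(x)\cdot a(y)\big),\qquad|\varphi(x)-\varphi(y)|^2=2\log\cosh d(x,y).\tag{1}$$
This is the kernel of Faraut and Harzallah [FH].

By (1), the isometry group of $\mathbb H$ acts on $E$ by affine isometries, in a unique way making $\varphi$ equivariant. The differential $d\varphi$ is isometric at $o$, hence everywhere. Moreover, for unit vectors $e\in T_x\mathbb H$ and $e'\in T_y\mathbb H$,
$$|\langle d\varphi(e),d\varphi(e')\rangle|\le1/\cosh d(x,y).\tag{2}$$
To see this, assume $x=o$. The scalar product is then $e\cdot da(e')$, and $|da(e')|\le\sqrt{1-|a(y)|^2}=1/\cosh d(o,y)$.

For $\xi\in E$, put $F_\xi=\langle\xi,\varphi\rangle$. The next estimate is of Kunze–Stein type.

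**Lemma 1.** $\ \|dF_\xi\|_{L^k(\mathbb H)}\le C|\xi|$.

**Proof.** Let $k'=k/(k-1)$, and let $W$ be a continuous vector field with compact support. Since $\int dF_\xi(W)=\langle\xi,\int d\varphi(W)\rangle$, it suffices by (2) to prove
$$I:=\iint\frac{|W(x)|\,|W(y)|}{\cosh d(x,y)}\le C\|W\|_{k'}^2 .$$

Use half-space coordinates $x=(p,s)$, $y=(q,t)$ in $\mathbb R^{k-1}\times(0,\infty)$, and set $h=s^{1-k}|W|$. The $L^{k'}$ norm of $h$ for Lebesgue measure equals $\|W\|_{k'}$, and
$$I=2\int\frac{h(p,s)\,h(q,t)}{|p-q|^2+s^2+t^2}\,dp\,ds\,dq\,dt .$$
The function $p\mapsto(|p|^2+s^2+t^2)^{-1}$ has norm $C(s^2+t^2)^{-1/k}$ in $L^{k/2}(\mathbb R^{k-1})$, and $2/k'+2/k=2$. Set $G(\log s)=s^{1/k'}\|h(\cdot,s)\|_{k'}$. Young's convolution inequality in the variables $p,q$ gives
$$I\le C\iint G(\alpha)\,G(\beta)\,\cosh(\alpha-\beta)^{-1/k}\,d\alpha\,d\beta .$$
A second application of Young's inequality bounds this by $C\|G\|_{k'}^2=C\|W\|_{k'}^2$. ∎

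**Proposition 1.** *There is a bounded alternating $k$-linear form $\Omega$ on $E$ which, as a constant differential form, is invariant under ${\rm Isom}^+(\mathbb H)$ and satisfies $\varphi^*\Omega=b_k\,{\rm vol}_{\mathbb H}$. Here $b_k$ is the volume of the unit ball of $\mathbb R^k$.*

**Proof.** Set
$$\Omega(\xi_1,\dots,\xi_k)=\int_{\mathbb H}dF_{\xi_1}\wedge\dots\wedge dF_{\xi_k}.$$
This is bounded, by Lemma 1 and Hölder's inequality. If $\gamma_*$ is the linear part of the action of $\gamma$, then $F_{\gamma_*\xi}\circ\gamma-F_\xi$ is constant. This gives the invariance.

It therefore suffices to compute $\varphi^*\Omega$ at $o$. For $\xi_i=d\varphi_o(e_i)$ the function $F_{\xi_i}$ is the Klein coordinate $a_i$, and $\int da_1\wedge\dots\wedge da_k=b_k$. ∎

**Remark.** The idea of calibrating an equivariant image of $\mathbb H$ in Hilbert space is due to Besson, Courtois and Gallot [BCG]. Their target is a sphere. We need a target of nonpositive curvature, hence the affine action.

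## 3. Construction of a barrier by Hahn–Banach

Fix an integer $n\ge1$. Let $\mathcal U$ be the set of $1$-Lipschitz functions $u:\mathbb H\to\mathbb R$ such that $u''\ge-1/n$ along every unit speed geodesic, in the sense of distributions. Call a pair $(\xi,u)\in E\times\mathcal U$ *admissible* if $F_\xi+u\le0$ on $\mathbb H$. Define, on $\mathbb H\times E$,
$$\Psi(x,z)=\sup\{\langle\xi,z\rangle+u(x)\mid(\xi,u)\text{ admissible}\}\in[0,\infty].$$
This function is lower semicontinuous and vanishes on the graph of $\varphi$. It is invariant under the diagonal action of ${\rm Isom}(\mathbb H)$, since $\mathcal U$ is stable under isometries and under addition of constants.

The main point of the paper is that $\Psi$ is large away from the graph.

**Proposition 2.** *For all $(x,z)\in\mathbb H\times E$,*
$$|z-\varphi(x)|^2\le6\,\big(n+\Psi(x,z)\big).$$

We first prove the dual inequality. Let $\mathcal U_o=\{u\in\mathcal U\mid u(o)=0\}$. For a finitely supported probability measure $\mu$ on $\mathbb H$, set
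$$J(\mu)=\sup_{u\in\mathcal U_o}\Big(-\int u\,d\mu\Big)\ \ge 0.$$

**Lemma 2.** $\ \big|\int\varphi\,d\mu\big|^2\le6\,(n+J(\mu))$.

**Proof of the lemma.** Let $\theta\in\mathbb R^k$ be a unit vector, and consider the line through $o$ with direction $\theta$. Let $s(y)$ be the arclength coordinate of the projection of $y$ to this line, so that $\tanh s(y)=a(y)\cdot\theta$. Let $p(y)$ be $\log\cosh$ of the distance from $y$ to the line.

The functions $p$ and $s$ are smooth, their gradients are orthogonal, $|dp|\le1$ and $|ds|=e^{-p}$. The functions $p\pm s$ are Busemann functions. So along a unit speed geodesic $(p\pm s)''=1-(p'\pm s')^2\ge0$, which gives
$$p''\ge|s''|,\qquad|s''|=2|p's'|\le e^{-p}.\tag{3}$$

Define $\eta$ on $[0,\infty)$ by $\eta(0)=0$ and $\eta'(t)=\min(1,(2-t/n)_+)$, so that $0\le\eta\le3n/2$. Let $\zeta(t)=\sqrt{n^2+t^2}$, and set
$$w=n+\eta(p)-\zeta(s).$$
This function is $2$-Lipschitz, locally $C^{1,1}$, and vanishes at $o$. Since $|\eta''|,|\zeta''|\le1/n$ and $|\zeta'|\le1$, along a unit speed geodesic we have almost everywhere
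$$w''\ge\eta'(p)\,p''-|s''|-2/n .$$
By (3), the term $\eta'(p)p''-|s''|$ is nonnegative where $p\le n$, and is at least $-e^{-n}$ elsewhere. Thus $w''\ge-3/n$, and $w/3\in\mathcal U_o$. Since $|s|\le5n/2-w$, we obtain
$$\int|s|\,d\mu\le3\,(n+J(\mu)).$$

Now let $y'\in\mathbb H$, and choose $\theta$ such that $a(y')=|a(y')|\,\theta$. By (1),
$$\langle\varphi(y),\varphi(y')\rangle\le-\log\big(1-\tanh|s(y)|\big)\le2|s(y)|.$$
Hence $\langle\int\varphi\,d\mu,\varphi(y')\rangle\le6(n+J(\mu))$ for every $y'$. Integrating in $y'$ proves the lemma. ∎

**Proof of Proposition 2.** By invariance we may assume $x=o$. Let $\xi\in E$ and $A=n+\frac32|\xi|^2$. Equip $\mathbb R^{\mathbb H}$ with the product topology. Its dual is the space of real $0$-chains, that is, of finitely supported signed measures. The set $\mathcal U_o$ is convex and compact, and
$$\mathcal V=\{u\in\mathbb R^{\mathbb H}\mid u\le A-F_\xi\}$$
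is convex and closed.

Suppose that they are disjoint. By Hahn–Banach there is a $0$-chain $\mu\ne0$ with
$$\inf_{\mathcal U_o}\int u\,d\mu>\sup_{\mathcal V}\int u\,d\mu .$$
The supremum is finite, so $\mu\ge0$, and we may assume that $\mu$ is a probability measure. The inequality then reads $\langle\xi,\int\varphi\,d\mu\rangle>A+J(\mu)$. But Lemma 2 gives
$$\Big\langle\xi,\int\varphi\,d\mu\Big\rangle\le\tfrac32|\xi|^2+\tfrac16\Big|\int\varphi\,d\mu\Big|^2\le A+J(\mu),$$
a contradiction.

So there exists $u\in\mathcal U_o\cap\mathcal V$. The pair $(\xi,u-A)$ is admissible, whence $\Psi(o,z)\ge\langle\xi,z\rangle-n-\frac32|\xi|^2$. Taking $\xi=z/3$ gives $\Psi(o,z)\ge|z|^2/6-n$. ∎

The next lemma will make our example proper.

**Lemma 3.** *For every compact set $K\subset\mathbb H$ and every $t<\infty$, the set $\{(x,z)\mid x\in K,\ \Psi(x,z)\le t\}$ is compact.*

**Proof.** The function $h_x=\log\cosh d(x,\cdot)$ is $1$-Lipschitz and has Hessian between $0$ and $1$, so $-h_x/n\in\mathcal U$. Consider the vectors
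$$\frac{\varphi(y)-\varphi(x)}{1+h_x(y)/n},\qquad x\in K,\ y\in\mathbb H .$$
By (1) they tend to $0$ as $y\to\infty$, uniformly in $x$. Their closed convex hull $Q$ is therefore compact, and it contains $0$.

Suppose that $\langle\xi,\cdot\rangle\le1$ on $Q$, and let $x\in K$. The pair $(\xi,\,-F_\xi(x)-1-h_x/n)$ is admissible, so $\langle\xi,z-\varphi(x)\rangle\le1+\Psi(x,z)$. By Hahn–Banach again, $\Psi(x,z)\le t$ implies $z\in\varphi(x)+(1+t)Q$. The set in the statement is thus relatively compact, and it is closed by semicontinuity. ∎

## 4. A thin convex set in a twisted cone

We need manifolds whose systole is logarithmic in their volume. The argument is classical (cf. [BS]).

**Lemma 4.** *There is a cocompact lattice $\Gamma\subset{\rm Isom}^+(\mathbb H)$ whose nontrivial elements move every point by at least $2\pi n$, and such that $Y=\mathbb H/\Gamma$ has volume at most $e^{Cn}$.*

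**Proof.** The automorphism group over $\mathbb Z[\sqrt2]$ of the form $x_1^2+\dots+x_k^2-\sqrt2\,x_0^2$ has a finite index subgroup $\Gamma_0$ which is a cocompact lattice in ${\rm Isom}^+(\mathbb H)$. It embeds in ${\rm GL}_{2k+2}(\mathbb Z)$.

An element of $\Gamma_0$ which moves some point by less than $2\pi n$ is conjugate to an element of word length at most $Cn$. The entries of the latter are at most $e^{C'n}$ in absolute value. Take for $\Gamma$ the kernel of reduction modulo $q=\lceil e^{C'n}\rceil+2$. It is normal, and its index is at most $q^{(2k+2)^2}$. ∎

From now on $n$ is large, and we set
$$\lambda=n^{-3/4},\qquad R=\tfrac14\log n\ \ge4 .$$

The manifold $Y$, with distances divided by $n$, is CAT(1). Its hyperbolic cone $\widehat B$ is thus CAT($-1$). Away from the apex it has the metric $dr^2+n^{-2}\sinh^2r\,|dx|^2$. (Cones over rescaled spaces without short loops were used by Gromov [Gr2] and Kondo [K] to put expanders in CAT(0) spaces.)

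Let $N=(\mathbb H\times E)/\Gamma$, a flat bundle of affine Hilbert spaces over $Y$. On $[0,\infty)\times N$ consider the length element
$$dr^2+n^{-2}\sinh^2r\,|dx|^2+\lambda^2\rho^2\,|dz|^2,\qquad\rho=(r-1)_+ .\tag{4}$$
Take the infimum of the lengths of Lipschitz paths, and identify points at distance zero. This gives a length space $\widehat X$ with a $1$-Lipschitz projection $\pi:\widehat X\to\widehat B$. The fibres over $\{r\le1\}$ are points, and $r$ is the distance to the apex. Paths in $\widehat B$ which avoid the apex lift to paths of the same length, by keeping $z$ locally constant.

**Lemma 5.** *$\widehat X$ is a Hadamard space.*

**Proof.** Over $\{r<1\}$, the map $\pi$ is a local isometry. Let $U\subset\widehat B$ be a small closed ball avoiding the apex. The flat bundle is trivial over $U$, so $\pi^{-1}(U)$ with its length metric is $U\times_{\lambda\rho}E$. Since $\rho$ is convex, this is a Hadamard space by 6) of section 1. Over the concentric ball of one quarter the radius, its distance agrees with that of $\widehat X$.

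Thus $\widehat X$ is locally CAT(0). It is complete, because the projection of a Cauchy sequence converges in $\widehat B$, and the sequence then converges in one of these local models. It is contractible by the $1$-Lipschitz maps $r\mapsto tr$, $0\le t\le1$. So it is CAT(0). ∎

The function $\Psi$ descends to $N$. Define
$$X_n=\{r\le1\}\ \cup\ \{1<r\le R,\ \ \rho\,\Psi(x,z)\le3n(\cosh R-\cosh r)\}\ \subset\widehat X .$$
This set is closed, and it contains the section $\Sigma=\{(r,x,\varphi(x))\mid r\le R\}$. So it projects onto the ball $B_n=\{r\le R\}$ of $\widehat B$.

**Proposition 3.** *(i) $X_n$ is convex and compact.*

*(ii) If $n$ is large enough, $d(p,q)\le d(\pi p,\pi q)+1$ for all $p,q\in X_n$.*

**Proof.** (i) Consider first a geodesic arc of $\widehat X$ contained in $\{r>1\}$, and lift it to a path $(r(t),x(t),z(t))$ in $(1,\infty)\times\mathbb H\times E$. Projecting $z$ orthogonally to an affine line does not increase length. By uniqueness of geodesics, $z$ stays locally on a line. So the arc is smooth and satisfies the usual geodesic equations for (4). The point $x$ moves along a geodesic of $\mathbb H$, with arclength parameter $\sigma(t)$, and
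$$(\rho^2z')'=0,\qquad(\sinh^2r\;\sigma')'=0,\qquad r''=\sinh r\cosh r\;\alpha^2+\lambda^2\rho\,|z'|^2,\tag{5}$$
where $\alpha=\sigma'/n$.

Let $(\xi,u)$ be admissible. Write $u(x(t))=\bar u(\sigma(t))$, so that $|\bar u'|\le1$ and $\bar u''\ge-1/n$. Set
$$\psi(t)=\langle\xi,z(t)\rangle+u(x(t)),\qquad\Theta=\rho\,\psi+3n(\cosh r-\cosh R).$$
We claim that $\Theta$ is convex on every interval where $\psi\ge0$.

By (5), $\sigma$ is either constant or a diffeomorphism onto its image, so we may differentiate in the sense of distributions. The terms containing $z'$ and $z''$ cancel, and we get
$$(\rho\psi)''=r''\psi+\rho\,\bar u''\sigma'^2+2(1-\rho\coth r)\,r'\,\bar u'\sigma' .$$
For $r>1$ one has $|1-\rho\coth r|\le2r$, and $r''\ge0$. So where $\psi\ge0$,
$$(\rho\psi)''\ge-nr\alpha^2-4nr\,|r'\alpha|\ge-3nr\,(r'^2+\alpha^2).$$
On the other hand, by (5),
$$(\cosh r)''\ge\cosh r\,(r'^2+\sinh^2r\;\alpha^2)\ge r\,(r'^2+\alpha^2).$$
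This proves the claim.

Now let $\gamma$ be a geodesic with endpoints in $X_n$. Since $r$ is convex, $r\le R$ on $\gamma$. Suppose that $\gamma(t_0)\notin X_n$. Let $I$ be the component of $\{t\mid r(t)>1\}$ containing $t_0$, and lift $\gamma|I$ as above. By the definition of $\Psi$, there is an admissible pair for which $\Theta(t_0)>0$. Let $I'$ be the component of $\{t\in I\mid\Theta(t)>0\}$ containing $t_0$. On $I'$ we have $\psi>0$, so $\Theta$ is convex there.

At each end of $I'$, the function $\Theta$ has a limit $\le0$. This is clear if $r>1$ at that end, since it is then a zero of $\Theta$ or an endpoint of $\gamma$. Suppose instead that $r\to1$. The vector $\rho^2z'$ is constant and $\lambda\rho|z'|$ is bounded by the speed, so $z'=0$. Also $x$ has bounded speed. Thus $\rho\psi\to0$, and $\Theta\to3n(\cosh1-\cosh R)<0$.

Convexity now gives $\Theta(t_0)\le0$, a contradiction. So $X_n$ is convex.

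For each $t>0$, the function $\Psi$ is bounded on $X_n\cap\{r\ge1+t\}$. This set is compact by Lemma 3, applied to a compact fundamental set for $\Gamma$. The rest of $X_n$ is within distance $t$ of the compact set $\{r\le1\}$. So $X_n$ is totally bounded, hence compact.

(ii) The distance from $(r,x,z)\in X_n$ to $(r,x,\varphi(x))\in\Sigma$ is at most $\lambda\rho|z-\varphi(x)|$. By Proposition 2, its square is at most
$$6\lambda^2\big(n\rho^2+3n\rho\cosh R\big)\le24\,\lambda^2n\,Re^R=24\,R\,n^{-1/4}.$$
This tends to $0$ as $n\to\infty$. It remains to treat points $p,q\in\Sigma$, with an error which also tends to $0$.

If the geodesic $[\pi p,\pi q]$ meets $\{r\le1\}$, lift it from both ends. The two lifts join up, because the fibres over $\{r\le 1\}$ are points. So $d(p,q)=d(\pi p,\pi q)$.

Otherwise the geodesic avoids the apex, so its projection to $Y$ has length less than $\pi n$. Lift it from $p=(r,x,\varphi(x))$, keeping $z$ constant. The lift ends at a point $(r_1,x_1,\varphi(x))$, where $q=(r_1,x_1,\varphi(x_1))$ and $d(x,x_1)<\pi n$. By (1), this point is within $\lambda R\sqrt{2\pi n}=\sqrt{2\pi}\,R\,n^{-1/4}$ of $q$. ∎

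## 5. Answer to Question 1

Let $T_n$ be the image of the fundamental cycle of $Y$ under $x\mapsto(R,x,\varphi(x))$. It is a $k$-cycle in $X_n$.

**Proposition 4.** *One has $0<{\rm M}(T_n)\le e^{Cn}$. If $j\ge1$ and $S$ is an integral current in $X_n$ with $\partial S=jT_n$, then*
$${\rm M}(S)\ge c\,(\log n)\,{\rm M}(jT_n).$$

**Proof.** The metric induced on $Y$ is $(n^{-2}\sinh^2R+\lambda^2(R-1)^2)\,|dx|^2$. Our choice of parameters gives $n^{-1}\sinh R\le\lambda$. Therefore
$${\rm M}(T_n)\le C(\lambda R)^k\,{\rm vol}(Y)\le e^{Cn}.\tag{6}$$

By Proposition 1, $\Omega$ defines a closed form on $N$. Consider the forms
$$\tau=\lambda^k(r-2)_+^{k+1}\,\Omega,\qquad d\tau=(k+1)\,\lambda^k(r-2)_+^k\,dr\wedge\Omega .$$
They are supported in $\{r\ge2\}$, where $\widehat X$ is a Riemannian Hilbert manifold. For the metric (4), the norm of $\Omega$ is at most $C(\lambda\rho)^{-k}$. Hence $\|d\tau\|\le C$.

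Lipschitz maps from subsets of Euclidean space to $E$ are differentiable almost everywhere. So we can integrate these forms over $T_n$ and $S$, using parametrizations as in 1) of section 1. We have $|S(d\tau)|\le C\,{\rm M}(S)$, and by Proposition 1
$$T_n(\tau)=b_k\,\lambda^k(R-2)^{k+1}\,{\rm vol}(Y).$$

Let us check Stokes' formula $S(d\tau)=jT_n(\tau)$. By a partition of unity on $Y$, it suffices to check it for $\chi\tau$, where $\chi$ is supported in a small ball over which $N$ is trivialized. Let $P_i$ be orthogonal projections of $E$ of finite rank, converging strongly to the identity. If $\Omega$ is replaced by $P_i^*\Omega$, then $\chi\tau$ becomes a finite combination of forms $f_0\,df_1\wedge\dots\wedge df_k$. Here $f_0=\chi\cdot(r-2)_+^{k+1}$, and $f_1,\dots,f_k$ are linear coordinates of $z$. The latter are Lipschitz on a compact neighbourhood of ${\rm spt}\,f_0$ in $X_n$, and we extend them to Lipschitz functions on $X_n$. For such forms, Stokes' formula is the definition of $\partial S$. Dominated convergence as $i\to\infty$ gives it for $\chi\tau$.

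Since $R-2\ge R/2$, we conclude with (6) that
$${\rm M}(S)\ge c\,j\,\lambda^kR^{k+1}\,{\rm vol}(Y)\ge c'R\,{\rm M}(jT_n).$$
The first inequality also shows that $T_n\neq0$. ∎

**Proof of Theorem 1.** Enumerate the spaces $X_n$, for all $k\ge2$ and all large $n$. Attach them by their apexes to distinct integer points of a ray. By Proposition 3 (i), the result $X$ is a proper Hadamard space.

The same construction with the balls $B_n$ gives a proper CAT($-1$) space. The projections $\pi$ fit together and preserve the distances to the apexes. So Proposition 3 (ii) gives (i) with $\varepsilon=1$.

Fix $k$ and let $v$ be large. Take $n=\lfloor(\log v)/C\rfloor$, with $C$ as in Proposition 4. Then ${\rm M}(T_n)\le v$, so some multiple $jT_n$ has mass between $v/2$ and $v$. There is a $1$-Lipschitz retraction $X\to X_n$, so fillings in $X$ are no smaller than fillings in $X_n$. Proposition 4 gives
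$${\rm FV}_{k+1}(v)\ge c\,v\log n\ge c'\,v\log\log v .$$

Finally, for $\varepsilon<1$, multiply all distances by $\varepsilon$. This preserves the CAT(0) and CAT($-1$) properties, and changes only the constants in (ii). ∎

**Remark.** The forms $d\tau$ together define a cocycle on $X$ which is bounded by a constant times the mass. By Proposition 4 and its proof, it has no primitive bounded in the same sense. This is the dual form of Theorem 1, in the language of [Si]. In particular, the lower bound also holds for the stable filling volume $\lim_j{\rm Fill}(jT)/j$.

## 6. Answer to Question 2

Let $X$ be a $\delta$-hyperbolic Hadamard space. In this section constants may also depend on $\delta$. Let $b$ be the distance to a base point, and let $(x|y)=\frac12(b(x)+b(y)-d(x,y))$. Hyperbolicity gives $(x|z)\ge\min((x|y),(y|z))-\delta$, and by induction
$$(x_0|x_\ell)\ge\min_i\,(x_i|x_{i+1})-\delta\lceil\log_2\ell\rceil.\tag{7}$$

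We construct a map which contracts every direction except that of $b$. The weights used below are a version of the partitions of unity with logarithmic loss which appear in Lipschitz extension theory [JLS], [LN]. Inequality (7) accounts for the second logarithm.

**Lemma 6.** *There exists $A=A(\delta)\ge4$ with the following property. Let $K\subset X$ be covered by $m\ge20$ balls of radius $2$, and let $D\ge A\log\log m$. Then there is a Lipschitz map $\Phi:K\to X$ such that $d(x,\Phi x)\le9D$ and*
$$d(\Phi x,\Phi y)\le\frac{60}D\,d(x,y)+18\,|b(x)-b(y)|\qquad\text{if }d(x,y)\le1 .\tag{8}$$

**Proof.** For $j\in\mathbb Z$, let $K_j=\{x\in K\mid|b(x)-jD|\le2D\}$. For $x,y\in K_j$, let $d_j(x,y)\in[0,\infty]$ be the infimum of $\sum d(x_i,x_{i+1})$ over finite sequences in $K_j$ from $x$ to $y$ with steps at most $4$. Thus $d_j=d$ on pairs at distance at most $4$.

By deleting points from a nearly optimal sequence, we may assume that any two consecutive steps add up to more than $4$. There are then at most $d_j(x,y)+2$ steps. Consecutive points satisfy $(x_i|x_{i+1})\ge(j-2)D-2$. So (7) gives
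$$d(x,y)\le8D+4+2\delta\big(1+\log_2(d_j(x,y)+2)\big).$$
If $A$ is large enough, it follows that
$$d_j(x,y)\le D^2\log(4m)\ \Longrightarrow\ d(x,y)\le9D.\tag{9}$$

Choose a set $Q_j\subset K_j$ of at most $m$ points, such that every point of $K_j$ is within $4$ of $Q_j$. For $q\in Q_j$ and $x\in K_j$, set
$$w_q(x)=\Big(e^{-d_j(x,q)/D^2}-\frac1{4m}\Big)_+,\qquad W(x)=\sum_qw_q(x).$$
Since $D\ge4$, we have $W\ge1/2$. Let $\mu_x$ be the probability measure with weights $w_q(x)/W(x)$, and let $\Phi_j(x)$ be its barycenter. By (9), $\mu_x$ is supported in the ball $B(x,9D)$, so $d(x,\Phi_jx)\le9D$.

If $x,y\in K_j$ and $d(x,y)\le1$, then
$$\sum_q|w_q(x)-w_q(y)|\le\frac{2\,d(x,y)}{D^2}\sum_q\Big(w_q(x)+\frac1{4m}\Big)\le\frac{3\,d(x,y)}{D^2}\,W(x).$$
Hence $\|\mu_x-\mu_y\|_{\ell^1}\le6\,d(x,y)/D^2$. The union of the two supports has diameter at most $20D$. By 4) of section 1,
$$d(\Phi_jx,\Phi_jy)\le\frac{60}D\,d(x,y).$$

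For $x\in K$ and $|t-b(x)|\le1$, write $t=(j+s)D$ with $0\le s\le1$. Then $x\in K_j\cap K_{j+1}$. Let $G(x,t)$ be the point at proportion $s$ along the geodesic from $\Phi_jx$ to $\Phi_{j+1}x$. It lies in $B(x,9D)$, and it is $18$-Lipschitz in $t$. By convexity of the metric, $d(G(x,t),G(y,t))\le60\,d(x,y)/D$ whenever both points are defined and $d(x,y)\le1$.

The map $\Phi(x)=G(x,b(x))$ therefore satisfies (8). It is globally Lipschitz because its displacement is bounded. ∎

**Proof of Theorem 2.** As in [We1], we reduce the mass repeatedly. Let $T$ be a $k$-cycle of mass $v\ge20$. We claim that there is a cycle $T'$ with
$${\rm M}(T')\le v/2,\qquad{\rm Fill}(T-T')\le Cv\log\log v.\tag{10}$$

Take the thick-thin decomposition of $T$. Coning off the cycles $T_i$, $i\ge1$, gives ${\rm Fill}(T-T_0)\le Cv$. If ${\rm M}(T_0)\le v/2$, take $T'=T_0$.

Otherwise the lower density bound holds for all radii $t\le1$. So $K={\rm spt}\,T_0$ is compact, and it is covered by $m$ balls of radius $2$, with $20\le m\le Cv$. Apply Lemma 6 with $D=A'\log\log v$, where $A'=A'(k,\delta)$ is large.

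Let $\psi$ be one of the maps parametrizing $T_0$. At almost every point, its metric derivative is a norm $\|\cdot\|$ on $\mathbb R^k$, and $b\circ\psi$ has a differential $\beta$ with $|\beta(e)|\le\|e\|$. By (8), the metric derivative of $\Phi\circ\psi$ is at most $(60/D)\|e\|+18|\beta(e)|$. Choose a Euclidean norm within a factor $\sqrt k$ of $\|\cdot\|$, and an orthonormal basis with $k-1$ vectors in $\ker\beta$. This shows that
$${\rm Jac}(\Phi\circ\psi)\le CD^{1-k}\,{\rm Jac}(\psi).$$

Thus $T'=\Phi_\#T_0$ has mass at most $CD^{1-k}v$. Since $k\ge2$, this is at most $v/2$ when $A'$ is large. The map $\Phi$ is locally $33$-Lipschitz and moves points by at most $9D$. So 2) of section 1 gives ${\rm Fill}(T_0-T')\le CDv$, which proves (10).

Iterate (10) until the mass is less than $20$. The costs are bounded by a geometric series, whose sum is at most $Cv\log\log v$. A cycle $T''$ of mass less than $20$ satisfies ${\rm Fill}(T'')\le C\,{\rm M}(T'')^{1+1/k}\le C'\,{\rm M}(T'')$. This treats the last cycle, as well as the case $v<20$. ∎
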